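\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

{\raggedright\Large\bf
Sunada's no-gap conjecture for maximal abelian covers
of graphs and hyperbolic surfaces\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We prove that the Laplacian on the maximal abelian cover of a finite graph without
vertices of degree one has no spectral gaps, both for discrete and for quantum graphs.
The corresponding conjecture for closed hyperbolic surfaces is shown to be false in
every genus $g\ge3$. Both proofs rest on the reduction of a magnetic network to a
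matrix acting on its nodes.

\section{Introduction}

This paper is concerned with spectral gaps in the periodic structures which have as
many periods as the topology permits, the maximal abelian covers.

Periodic operators have band spectra, and gaps between the bands are easy to produce.
One can attach pendant decorations to a graph~\cite{SA}, or join the cells of a manifold
by thin necks~\cite{post}; see the survey~\cite{kuch}. The maximal abelian cover
$X^\ab$ of a compact space $X$ is the cover with deck group $H_1(X,\ZZ)$. Its
quasimomenta are all possible Aharonov--Bohm fluxes through the cycles of $X$, so its
bands are wider than those of any other abelian cover. One may then expect them to
leave no gaps when $X$ is locally homogeneous.

This expectation is known as Sunada's no-gap conjecture, see~\cite{sun,kuch}, and it has
two forms. The first says that for a closed surface $X$ of constant negative curvature
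the Laplacian on $X^\ab$ has spectrum $[0,\infty)$. The second, the full spectrum
conjecture of Higuchi and Shirai~\cite{HS}, says that the transition operator on the
maximal abelian cover of a finite regular graph of degree at least two has spectrum
$[-1,1]$. The same question arises for every graph without pendant vertices.
The answer is known to be positive if all degrees are even, where an Euler circuit
provides explicit Bloch waves, and for regular graphs of odd degree with suitable
factorizations, for example bipartite ones~\cite{HS,HN}. The hexagonal quantum graph with
unequal edges was analyzed in~\cite{ET}. The companion problem of eigenvalues on maximal
abelian covers of regular graphs was solved in~\cite{LMST}. To our knowledge, both forms
of the no-gap conjecture have remained open.

Our starting point is the method of Pankrashkin~\cite{kp}. He expresses the spectrum
of a quantum graph with external fields through a Weyl matrix on the vertices, which for
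identical edges is a tight-binding Hamiltonian; earlier scalar versions are
in~\cite{alx,jvb,cat}. In~\cite{kp} the discrete operator serves to study the continuous
one. For graphs we go in the opposite direction: a gap of the discrete operator
gives two geometric objects which live inside the edges, and on the quantum graph they
are seen to be incompatible. For surfaces we go in the original direction, with long
collars as the edges.

We settle both forms of the conjecture, with opposite answers. In section~\ref{sec-gr} we
show that there are no gaps for any finite quantum graph without pendant vertices,
whatever the edge lengths (theorem~\ref{thm-metric}). This gives the discrete conjecture
with no regularity assumption (theorem~\ref{thm-disc}). In section~\ref{sec-surf} we
construct, in every genus $g\ge3$, closed hyperbolic surfaces whose maximal abelian
covers have arbitrarily many gaps (theorem~\ref{thm-surf}). We do not know whether gaps
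occur in genus two. The Appendix contains a statement on magnetic matrices which is
used in section~\ref{sec-gr}.

\section{Maximal abelian covers of graphs}\label{sec-gr}

\subsection{Magnetic Laplacians and the vertex matrix}

Let $G=(V,E)$ be a finite connected graph with at least one edge. Loops and multiple
edges are allowed, and a loop contributes two to the degree. Giving each edge a length
$l_e>0$ we obtain a metric graph $\Gamma$. Functions in $H^1(\Gamma)$ are continuous at
the vertices. The Laplacian on $\Gamma$ or $\Gamma^\ab$ is the operator of the form
$\int|f'|^2$ on $H^1$, which corresponds to Kirchhoff conditions. The transition operator
on $G$ or $G^\ab$ is
\[
(Pf)_v=\frac1{\deg v}\sum_{vw}f_w ,
\]
the sum being taken over the oriented edges leaving $v$.

A \emph{flux} $\theta$ assigns to the oriented edges numbers
$\theta_{vw}=-\theta_{wv}\in\RR/2\pi\ZZ$. Let $L_\theta$ be the operator of the form
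$\int_\Gamma|f'+i\omega f|^2$, where the real potential $\omega$ has integral
$\theta_{vw}$ over the edge $vw$. Let $P_\theta$ be obtained from $P$ by replacing $f_w$
with $e^{i\theta_{vw}}f_w$. By the Floquet--Bloch theory~\cite{BK,sun}, the spectrum of
the Laplacian on $\Gamma^\ab$ is the union of the spectra of all $L_\theta$, and the
spectrum of $P$ on $G^\ab$ is the union of the spectra of all $P_\theta$.

Let $k>0$ satisfy $kl_e<\pi$ for all $e$. A solution of the eigenvalue equation on an edge
is then determined by its end values. Substituting it into the vertex conditions one obtains
the following special case of \cite[theorem~3 and proposition~5]{kp}.

\begin{prop}\label{prop-red}
The number $k^2$ is an eigenvalue of $L_\theta$ iff the Hermitian matrix $H_\theta$ with
the quadratic form
\[
H_\theta[f]=\sum_{e=vw\in E}
\frac{\big(|f_v|^2+|f_w|^2\big)\cos kl_e-2\re\big(e^{i\theta_{vw}}\bar f_vf_w\big)}
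{\sin kl_e},\qquad f\in\CC^V,
\]
is singular. If all $l_e=1$, this happens iff $\cos k$ is an eigenvalue of $P_\theta$.
\end{prop}

\subsection{Geometry of a gap}

Assume in this subsection that a number $k^2>0$ is \emph{not} in the spectrum of the
Laplacian on $\Gamma^\ab$. By rescaling the lengths we make $k=1$. By inserting vertices of
degree two, which does not change the operators, we make the graph simple and all
$l_e<\pi$. Then
\begin{equation}\label{eq-H}
H_\theta[f]=\sum_{v\in V}d_v|f_v|^2
-2\sum_{vw\in E}m_{vw}\re\big(e^{i\theta_{vw}}\bar f_vf_w\big),
\end{equation}
with $d_v=\sum_{e\ni v}\cot l_e$ and $m_e=1/\sin l_e>0$. All $H_\theta$ are invertible,
so the number $n$ of negative eigenvalues does not depend on $\theta$. For real
functions $f$ put
\[
q[f]=\int\big(f'^2-f^2\big).
\]

\begin{lemma}\label{lem-cert}
{\rm(a)} There are $n$ disjoint connected open sets $U_1,\dots,U_n\subset\Gamma$
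containing no cycles, and functions $\psi_j\in H^1(\Gamma)$ vanishing outside $U_j$, such that
$q[\psi_j]<0$.

{\rm(b)} There is a set $D\subset\Gamma$ of $n$ points such that $q[f]>0$ for every
non-zero $f\in H^1(\Gamma)$ vanishing on $D$.
\end{lemma}

\begin{proof}
(a) Proposition~\ref{prop-app} in the Appendix gives a function $u\ge0$ on $V$ with zero
set $Z$, and a forest $(V\setminus Z,F)$, such that $|Z|+|F|=|V|-n$ and
\begin{equation}\label{eq-sub}
d_vu_v-\sum_{vw\in F}m_{vw}u_w+\sum_{vw\notin F}m_{vw}u_w<0,\qquad v\notin Z .
\end{equation}
The forest has $|V|-|Z|-|F|=n$ components. On each edge $e=vw$, identified with $[0,l_e]$,
put
\begin{equation}\label{eq-psi}
\psi(x)=\frac{\big|u_v\sin(l_e-x)\pm u_w\sin x\big|}{\sin l_e},
\end{equation}
with the plus sign exactly for $e\in F$. The function $\psi$ is continuous on $\Gamma$. It
is positive on the edges of $F$, and on any other closed edge it has one zero or vanishes
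identically. Hence the set $\{\psi>0\}$ has $n$ components $U_j$, each consisting of a
component of the forest with some half-open segments attached.

Let $\psi_j$ be $\psi$ on $U_j$ and zero elsewhere. The left-hand side of~\eqref{eq-sub} is
minus the sum of the outgoing derivatives of $\psi$ at $v$. As $\psi''=-\psi$ on the edges of
$U_j$, integration by parts gives $q[\psi_j]<0$.

(b) The matrices $-H_{\theta+\pi}$ have the form~\eqref{eq-H} with $-d_v$ in place of $d_v$,
and they have $n$ positive eigenvalues. Proposition~\ref{prop-app} gives new $u$, $Z$, $F$
with $|Z|+|F|=n$ and
\[
c_v:=d_vu_v+\sum_{vw\in F}m_{vw}u_w-\sum_{vw\notin F}m_{vw}u_w>0,\qquad v\notin Z .
\]
On each edge of $F$ define $\psi$ by~\eqref{eq-psi} with the minus sign. It has one interior
zero there. Let $D$ consist of these zeros and of $Z$, and let $f$ vanish on $D$.

On a segment shorter than $\pi$ the form $q$ with given end values is minimized by the
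solution of $f''=-f$. If $e=vw\in F$, the minimizer between $v$ and the point of $D$ is
$f_v\psi/u_v$, so this segment contributes at least $(\cot l_e+m_eu_w/u_v)f_v^2$.
An edge $e=vw\notin F$ contributes at least
\[
(f_v^2+f_w^2)\cot l_e-2m_ef_vf_w\ge
\Big(\cot l_e-m_e\frac{u_w}{u_v}\Big)f_v^2+\Big(\cot l_e-m_e\frac{u_v}{u_w}\Big)f_w^2,
\]
where the term of an endpoint lying in $Z$ is omitted. Summing, we get
$q[f]\ge\sum_{v\notin Z}c_vf_v^2/u_v$. This is positive unless $f$ vanishes on $V$. In that
case $q[f]>0$ for $f\ne0$, because all $l_e<\pi$.
\end{proof}

\subsection{Absence of gaps}

The two parts of lemma~\ref{lem-cert} will be compared by exchanging the boundary values
at the root and at the leaves of a tree.

\begin{lemma}\label{lem-tree}
Let $U$ be a compact metric tree with edges shorter than $\pi$, and let $x\in U$ not be a
leaf. Assume that $q$ is positive definite on the functions vanishing at $x$ and at all
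leaves, and that $q[\psi]<0$ for some $\psi$ vanishing at all leaves. Then there is
$f\in H^1(U)$ with $f(x)=0$, $f=1$ at all leaves, and $q[f]<0$.
\end{lemma}

\begin{proof}
Make $x$ a vertex and the root. Consider a subtree formed by a vertex $v$ and one or several
of the branches descending from it. The minimum of $q$ over the functions on this subtree
which equal $s$ at $v$ and $t$ at the leaves of $U$ exists by the positivity assumption. It is
a quadratic form $As^2-2Bst+Ct^2$. We claim that
\begin{equation}\label{eq-inv}
B\ge\sqrt{1+A^2},\qquad C\le A .
\end{equation}
For a single edge of length $l$ one has $A=C=\cot l$ and $B=1/\sin l$, so \eqref{eq-inv}
holds. When several branches are joined at their root, the coefficients add up, and
\eqref{eq-inv} persists by the triangle inequality.

It remains to attach an edge of length $l$ above the root of a subtree. Put $c=\cot l$. The
positivity assumption gives $c+A>0$. Minimizing over the value at the old root we obtain the
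new coefficients
\[
A'=\frac{cA-1}{c+A},\qquad B'=\frac{B\sqrt{1+c^2}}{c+A},\qquad C'=C-\frac{B^2}{c+A}.
\]
They satisfy $B'>0$ and
\[
\frac{B'^2}{1+A'^2}=\frac{B^2}{1+A^2},\qquad A'-C'=A-C+\frac{B^2-1-A^2}{c+A},
\]
which proves~\eqref{eq-inv} by induction. For the whole tree we have
$A\psi(x)^2\le q[\psi]<0$. Hence $C\le A<0$, and the minimizer with $s=0$, $t=1$ is the
required function.
\end{proof}

We can now prove the first main result.

\begin{thm}\label{thm-metric}
Let $\Gamma$ be a compact connected metric graph in which all degrees are at least two. Then the
spectrum of the Laplacian on $\Gamma^\ab$ is $[0,\infty)$.
\end{thm}

\begin{proof}
The spectrum is a closed subset of $[0,\infty)$. If it omits a positive number, we can apply
lemma~\ref{lem-cert}. Each $U_j$ meets $D$, since otherwise $\psi_j$ would vanish on $D$.
There are $n$ disjoint sets and $n$ points, so $D=\{x_1,\dots,x_n\}$ and
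$D\cap U_j=\{x_j\}$.

The completion of $U_j$ in its path metric is a compact tree. As $\Gamma$ has no vertices of
degree one, the leaves of this tree are exactly the added points. A function on the tree
which vanishes at $x_j$ and at the leaves extends by zero to a function on $\Gamma$ vanishing
on $D$. So the assumptions of lemma~\ref{lem-tree} hold, and it gives a function $f_j$.

Put $f=f_j$ on $U_j$ and $f=1$ elsewhere. Then $f\in H^1(\Gamma)$ vanishes on $D$, and
\[
q[f]=\sum_jq[f_j]-\operatorname{length}\Big(\Gamma\setminus\bigcup_jU_j\Big)<0,
\]
also for $n=0$. This contradicts lemma~\ref{lem-cert}(b).
\end{proof}

Take now all $l_e=1$. By theorem~\ref{thm-metric} and proposition~\ref{prop-red}, each number
$\cos k$ with $0<k<\pi$ is an eigenvalue of some $P_\theta$. As the spectrum of $P$ is a closed
subset of $[-1,1]$, we have proved the full spectrum conjecture.

\begin{thm}\label{thm-disc}
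Let $G$ be a finite connected graph in which all degrees are at least two. Then the transition
operator on $G^\ab$ has spectrum $[-1,1]$. In particular, if $G$ is $d$-regular with $d\ge2$,
then the adjacency operator of $G^\ab$ has spectrum $[-d,d]$.
\end{thm}

The assumption on the degrees cannot be dropped. For a loop with one pendant edge one has
$\det P_\theta=-1/3$ for all $\theta$, so $0$ lies in a gap.

\section{Maximal abelian covers of hyperbolic surfaces}\label{sec-surf}

\subsection{Description of the surfaces}

Fix integers $g\ge3$ and $N\ge1$, and a tree with $g$ leaves and $g-2$ vertices of degree
three. Call an edge \emph{outer} if it ends at a leaf, and \emph{inner} otherwise. For a large
parameter $T$ put
\[
T_e=T\ \text{ for outer edges},\qquad T_e=\frac T{N+1}\ \text{ for inner edges}.
\]
Replace each leaf by a hyperbolic one-holed torus and each other vertex by a pair of pants.
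Glue them according to the tree, with any twists, along geodesics of lengths
$\ell_e=8e^{-T_e}$. This gives a closed orientable surface $X_T$ of genus $g$ and
curvature $-1$.

It remains to specify the tori. Let $\Lambda=\mathrm{PSL}_2(\ZZ)$, and let $\Lambda(2)$ be
its principal congruence subgroup of level two. Put
\[
Y_1=[\Lambda,\Lambda]\backslash\HH,\qquad Y_3=\Lambda(2)\backslash\HH .
\]
The surface $Y_1$ is a torus with one cusp, of width $h=6$, and $Y_3$ is a sphere with three
cusps, of width $h=2$. We give each one-holed torus the interior Fenchel--Nielsen coordinates
of $Y_1$. A cusp will always be moved to infinity by an element of $\Lambda$. In the coordinates
$t=\log(y/h)$ and $\varphi=x/h\in\RR/\ZZ$ its metric is $dt^2+e^{-2t}d\varphi^2$.

Near the geodesic of an edge $e$ the metric of $X_T$ is
$d\rho^2+\ell_e^2\cosh^2\!\rho\,d\varphi^2$. On each side of it put
\[
s=|\rho|+\log4,\qquad t=T_e-s,\qquad\text{so that}\quad
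\ell_e\cosh\rho=e^{-t}\big(1+e^{-2|\rho|}\big).
\]
We use two standard facts on pinching~\cite{bus,wol}. For large $T$ the collars $\{t\ge0\}$
are embedded and disjoint. As $T\to\infty$, the metrics on the tori and on the pants converge to
those of $Y_1$ and $Y_3$, smoothly on compact sets, with $(t,\varphi)$ becoming the cusp
coordinates.

By the Floquet--Bloch theory~\cite{kuch}, the spectrum of the Laplacian $\Delta\ge0$ on
$X_T^\ab$ is the union of the spectra of the Laplacians on $X_T$ twisted by the unitary
characters of $H_1(X_T,\ZZ)$. All our geodesics separate the surface. Hence every character is
trivial on the collars and on the pants, and the fluxes act in the tori only.

\subsection{Solutions at the threshold}

Let $Y$ be $Y_1$ with any unitary character, or $Y_3$ with the trivial one. In both cases the
character is trivial around the cusps. Denote by $u_0$ the mean value over $\varphi$ of a
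function $u$ in a cusp. A \emph{threshold solution} is a twisted solution of $\Delta u=u/4$ on
$Y$ such that $\int|u-u_0|^2d\varphi$ is bounded in each cusp. By separation of variables,
$u-u_0$ and its derivatives then decay exponentially in $y$, and in the $j$th cusp
\[
u_0=e^{t/2}(a_j+b_jt).
\]
For two threshold solutions $u$, $\hat u$ with the same character, Green's formula gives
\begin{equation}\label{eq-green}
\sum_j\Big(a_j\overline{\hat b_j}-b_j\overline{\hat a_j}\Big)=0 .
\end{equation}
The next lemma combines the truncation of the constant term, as in~\cite{cdv1}, with
Roelcke's classical estimate for cusp forms, see~\cite{iw}.

\begin{lemma}\label{lem-van}
If in every cusp the mean value of a threshold solution $u$ vanishes at some height
$y\in[1,3]$, then $u=0$.
\end{lemma}

\begin{proof}
The cusp regions $y>1$ are embedded and disjoint. Subtract $u_0$ from $u$ above the given
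horocycles, and call the result $w$. This function is continuous. The jump of its normal
derivative is constant along each of these horocycles, where $w$ has zero mean. Hence Green's
formula gives $\int_Y|\nabla w|^2=\frac14\int_Y|w|^2$.

Consider the strips $0\le x\le h$, $y\ge\sqrt3/2$, one for each cusp. They cover $Y$ at least
once and, almost everywhere, at most twice. Indeed, the set $|x|\le1/2$, $y\ge\sqrt3/2$ contains
the standard fundamental domain of $\Lambda$, and it lies in the union of this domain and its
image under $z\mapsto-1/z$.

In each strip the mean $w_0$ vanishes for $y\ge3$, so $|w_0(y)|^2\le(3-y)\int|w_0'|^2dy$ for
$y\le3$. Therefore
\[
\int_{\sqrt3/2}^\infty|w_0|^2\frac{dy}{y^2}
\le\big(2\sqrt3-1-\log(2\sqrt3)\big)\int_{\sqrt3/2}^\infty|w_0'|^2dy .
\]
By Wirtinger's inequality and $h\le6$,
\[
\iint|w-w_0|^2\frac{dx\,dy}{y^2}\le\frac{12}{\pi^2}\iint|\partial_xw|^2dx\,dy .
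\]
Both constants are less than $5/4$. It follows that
$\int_Y|w|^2\le\frac52\int_Y|\nabla w|^2=\frac58\int_Y|w|^2$. Thus $w=0$, and $u=0$ by
analyticity.
\end{proof}

On $Y_1$ the heights $y=1$ and $y=3$ correspond to
\[
t_-=-\log6=-1.791\ldots,\qquad t_+=-\log2=-0.693\ldots
\]
This gives a restriction which holds for all values of the fluxes.

\begin{lemma}\label{lem-torus}
For any character, a non-zero threshold solution on $Y_1$ satisfies
$(a+bt_-)\overline{(a+bt_+)}>0$.
\end{lemma}

\begin{proof}
By~\eqref{eq-green} with $\hat u=u$ the number $a\bar b$ is real. After multiplying $u$ by a
phase we may assume that $a$ and $b$ are real. By lemma~\ref{lem-van}, $a+bt$ has no zero in
$[t_-,t_+]$.
\end{proof}

For $Y_3$ the relation between the vectors $a=(a_j)$ and $b=(b_j)$ is explicit. It is the
threshold form of the classical scattering matrix of $\Lambda(2)$, and we include the computation.
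Let $J$ be the $3\times3$ matrix of ones and $\gamma$ be Euler's constant.

\begin{lemma}\label{lem-pants}
Every threshold solution on $Y_3$ satisfies $a=-Kb$, where
\[
K=\kappa+(\log2)\,J,\qquad\kappa=\log\frac\pi4-\gamma=-0.818\ldots
\]
\end{lemma}

\begin{proof}
The completed Eisenstein series of $\Lambda$ has constant term
$\xi(2s)y^s+\xi(2-2s)y^{1-s}$, see~\cite[chapter~3]{iw}, where
\[
\xi(s)=\pi^{-s/2}\,\Gamma(s/2)\,\zeta(s)=\frac1{s-1}+\frac{\gamma-\log4\pi}2+O(s-1).
\]
Its value $\mathcal E(z)$ at $s=1/2$ is a $\Lambda$-invariant solution of
$\Delta\mathcal E=\mathcal E/4$. It equals $\sqrt y\,(\log y+\gamma-\log4\pi)$ up to
exponentially decaying terms.

The function $\mathcal E(2z)$ is a threshold solution on $Y_3$. In the coordinates of the cusps
$0$ and $1$ it becomes $\mathcal E(z/2)$. Substituting $y=2e^t$ we find its coefficients
\[
\hat b=(2,1,1),\qquad\hat a=-\kappa\hat b-(4\log2)(1,1,1)=-K\hat b .
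\]
The group $\Lambda$ permutes the cusps transitively, so we obtain three solutions with
$\hat a=-K\hat b$ whose vectors $\hat b$ span $\CC^3$. Now \eqref{eq-green} shows that $a+Kb$
is orthogonal to each of these vectors.
\end{proof}

\subsection{Reduction to a finite linear system}

We consider energies slightly above $1/4$,
\begin{equation}\label{eq-E}
E_T(m)=\frac14+r^2,\qquad r=\frac{\pi m}{T-\sigma},
\end{equation}
where $\sigma\in\RR$ is fixed. For $m\in\{1,\dots,N\}$ each half of an outer collar is close to
a resonance, and the inner collars are not. Limits of eigenfunctions under pinching were
studied in~\cite{ji,wol}. Here we also need the relations between the limits on the two sides
of a collar.

\begin{prop}\label{prop-lim}
Let $m\in\{1,\dots,N\}$. Assume that $E_T(m)$ lies in the spectrum of $X_T^\ab$ for a sequence
$T\to\infty$. Then there are threshold solutions on the limit pieces, not all zero, with the
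following property. If $(a,b)$ and $(a',b')$ are the coefficients in the two cusps arising from
an edge $e$, then
\begin{gather}
b=b'=0\quad\text{for inner }e,\label{eq-in}\\
a+\sigma b=-\frac\pi2\,b',\quad a'+\sigma b'=-\frac\pi2\,b\quad\text{for outer }e.
\label{eq-out}
\end{gather}
\end{prop}

\begin{proof}
Let $u$ be a twisted eigenfunction on $X_T$ with the eigenvalue $E_T(m)$. Normalize it to have
$L^2$ norm one on the complement of the regions $\{t>1\}$ of the collars. We pass to
subsequences without comment; in particular, the characters converge.

In a collar the function $v=(\ell_e\cosh\rho)^{1/2}u_0$ solves
\begin{equation}\label{eq-ode}
-v''+\frac{v}{4\cosh^2\rho}=r^2v .
\end{equation}
Extend it to a solution on the whole line. The potential decays exponentially, so the usual
Volterra equation gives, on the side $\rho>0$,
\begin{equation}\label{eq-AB}
v=A\cos rs+B\,\frac{\sin rs}r+O\big((|A|+|B|)\,se^{-2s}\big),
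\end{equation}
uniformly in $r\in[0,1]$. The map from the Cauchy data at $\rho=0$ to $(A,B)$ is invertible and
continuous in $r\in[0,1]$. The same holds on the other side, with coefficients $(A',B')$.

For $r=0$ equation~\eqref{eq-ode} is solved by the Legendre functions $P_{-1/2}(\pm\tanh\rho)$.
One has $P_{-1/2}(1)=1$ and $P_{-1/2}(x)=\frac1\pi\log\frac{32}{1+x}+o(1)$ as $x\to-1$. So each of
these solutions tends to $1$ on one side and equals $2s/\pi+o(1)$ on the other. By continuity,
all solutions of~\eqref{eq-ode} satisfy
\begin{equation}\label{eq-wall}
(A,A')=\frac\pi2\,(B',B)+o\big(|B|+|B'|\big),\qquad r\to0 .
\end{equation}

Write the main term of~\eqref{eq-AB} as $a\cos rt+b\,r^{-1}\sin rt$. Then
\begin{equation}\label{eq-ab}
A=a\cos rT_e+b\,\frac{\sin rT_e}r,\qquad B=ar\sin rT_e-b\cos rT_e .
\end{equation}
For bounded $t$ the remainder in~\eqref{eq-AB} is thus $O(T_e^2e^{-2T_e})(|a|+|b|)$. The
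normalization, used on $0\le t\le1$, shows that $a$ and $b$ are bounded. We may assume that
they converge, and then $u_0\to e^{t/2}(a+bt)$ locally uniformly.

The function $W(\rho)=\int|u-u_0|^2d\varphi$ satisfies in the collar
\[
W''+W'\tanh\rho\ge2\Big(\frac{4\pi^2}{\ell_e^2\cosh^2\rho}-E_T(m)\Big)W\ge0 .
\]
By the normalization, $W$ is bounded independently of $T$ on some circle with $0\le t\le1$ at
each end. By the maximum principle it is bounded on $\{t\ge1\}$. Thus $u$ is bounded in $L^2$ on
every compact part of each limit piece. By interior elliptic estimates it converges smoothly on
compact sets to threshold solutions. The normalization passes to the limit, so they are not all zero.

For an outer edge $rT_e=\pi m+r\sigma$, and \eqref{eq-ab} gives $(-1)^m(A,B)\to(a+\sigma b,-b)$.
Together with~\eqref{eq-wall} this proves~\eqref{eq-out}. For an inner edge
$rT_e\to\pi m/(N+1)\in(0,\pi)$. The numbers $B$, $B'$ are bounded by~\eqref{eq-ab}, hence $A$, $A'$
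are bounded by~\eqref{eq-wall}. The first equality in~\eqref{eq-ab} now gives $b=O(r)$, and
likewise $b'=O(r)$, which proves~\eqref{eq-in}.
\end{proof}

\subsection{Opening of gaps}

It remains to choose $\sigma$ so that the linear system has no non-zero solution for any fluxes.

\begin{thm}\label{thm-surf}
For all integers $g\ge3$ and $M\ge1$ there is a closed orientable hyperbolic surface $X$ of genus
$g$ such that the spectrum of the Laplacian on $X^\ab$ has at least $M$ gaps.
\end{thm}

\begin{proof}
Take $\sigma=-12/5$. We show first that for large $T$ none of the numbers $E_T(1),\dots,E_T(N)$
is in the spectrum of $X_T^\ab$. Otherwise we have the threshold solutions of
proposition~\ref{prop-lim}.

Consider one copy of $Y_3$, with coefficient vectors $a$ and $b$. Let $I$ be the set of its cusps
coming from outer edges, and let $K_I$ be the corresponding principal submatrix of $K$. Let
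$a',b'\in\CC^I$ collect the coefficients of the adjacent tori. By~\eqref{eq-in}, $b$ vanishes
outside $I$. Lemma~\ref{lem-pants} and \eqref{eq-out} give
\begin{equation}\label{eq-sys}
(K_I-\sigma)\,b_I=\frac\pi2\,b',\qquad a'=-\sigma b'-\frac\pi2\,b_I .
\end{equation}
The eigenvalues of $K_I-\sigma$ lie between $\kappa-\sigma=1.581\ldots$ and
$\kappa+3\log2-\sigma=3.660\ldots$ Hence $a'=-Qb'$, where the real symmetric matrix
\[
Q=\sigma+\frac{\pi^2}4\,(K_I-\sigma)^{-1}
\]
has its spectrum in $[-1.73,-0.83]\subset[t_-,t_+]$. Therefore
\[
\sum_{j\in I}(a_j'+b_j't_-)\overline{(a_j'+b_j't_+)}
=\big\langle(t_--Q)b',(t_+-Q)b'\big\rangle\le0 .
\]
By lemma~\ref{lem-torus} the solutions on the adjacent tori vanish. Then $b'=0$, and
\eqref{eq-sys} gives $b=0$; if $I$ is empty, $b=0$ holds from the start. So $a=-Kb=0$, and the
solution on $Y_3$ vanishes by lemma~\ref{lem-van}. As $g\ge3$, every torus is adjacent to some pair
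of pants. Thus all the solutions vanish, which is a contradiction.

We now separate these energies by points of the spectrum. Fix a non-zero
$\chi\in C_0^\infty(\frac14,\frac12)$ and a real $m\ge1$. In an outer collar take the test function
$(\cosh\rho)^{-1/2}\chi(\rho/T)\,e^{ir\rho}$, with $r$ as in~\eqref{eq-E}. By~\eqref{eq-ode}, for
large $T$ the distance from $E_T(m)$ to the spectrum is at most $Cm\pi^2/(T-\sigma)^2$, where the
positive integer $C$ depends only on $\chi$. Hence for $m\ge C$ the spectrum meets
$[E_T(m-C),E_T(m+C)]$.

Choose $N=2CM$ and then $T$ large. The $M$ numbers $E_T(2Cj)$, $j=1,\dots,M$, are outside the
spectrum, and there are points of the spectrum below the first, above the last, and between any two
of them. So they lie in $M$ different gaps.
\end{proof}

\section{Appendix. Magnetic matrices invertible for all fluxes}

Consider the matrices~\eqref{eq-H} on an arbitrary finite simple graph, not necessarily connected,
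with arbitrary $d_v\in\RR$ and $m_e>0$. We write $n_+$ for the number of positive eigenvalues of a
matrix or a quadratic form, and $H|_S$ for a principal submatrix.

\begin{prop}\label{prop-app}
Assume that $H_\theta$ is invertible for all $\theta$, and let $p=n_+(H_\theta)$. Then there are a
function $u\ge0$ on $V$, with zero set $Z$, and a set of edges $F$ such that $(V\setminus Z,F)$ is a
forest, $|Z|+|F|=p$, and \eqref{eq-sub} holds.
\end{prop}

The second variation used below comes from the theorem of Berkolaiko~\cite{ber} and
Colin de Verdi\`ere~\cite{cdv2}. It relates the nodal count of a nowhere vanishing eigenvector to the
Morse index of a simple eigenvalue as a function of the flux. Band edges were studied from this point
of view in~\cite{BCCM}, and polygons at the zeros of an eigenvector appear in~\cite{AG}. We have to
allow arbitrary multiplicities and zero sets, and for this we choose an eigenvector of maximal support.

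\begin{proof}
We use induction on $|V|$. If $p=|V|$, take $u=0$ and $F=\varnothing$. Otherwise let $\mu<0$ be the
maximum over $\theta$ of the largest negative eigenvalue of $H_\theta$, and put
$\widetilde H_\theta=H_\theta-\mu$. Then $n_+(\widetilde H_\theta)=p$ for all $\theta$, and some
$\widetilde H_\theta$ is singular.

Among all pairs $(\theta^0,u)$ with $\widetilde H_{\theta^0}u=0$ choose one for which the support $S$
of $u$ has the most elements. After a gauge transformation $u\ge0$. Let $Z_0$ be the set of vertices
outside $S$ with a neighbor in $S$, and put $R=V\setminus(S\cup Z_0)$. There are no edges between $S$
and $R$. The phases of the edges which do not meet $S$ play no role in the equation for $u$.

\emph{Step 1. The matrix $\widetilde H_\theta|_R$ is invertible for all $\theta$.}
Suppose that it annihilates some $f\ne0$, and replace the phases of $\theta^0$ inside $R$ by those of
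$\theta$. Then $u+\varepsilon f$ satisfies the eigenvalue equation on $S\cup R$, whatever the phases of
the edges meeting $Z_0$.

Recall that positive numbers are the moduli of complex numbers with zero sum iff the largest does not
exceed the sum of the others. For $z\in Z_0$ the numbers $m_{zv}u_v$, over the neighbors $v\in S$, have
this property. For small $\varepsilon>0$ it persists when the non-zero numbers $\varepsilon m_{zw}|f_w|$
are added to the list. So the phases of the edges from $z$ to $S\cup R$ can be chosen to satisfy the
equation at $z$, independently for different $z$. This contradicts the maximality of $S$.

In particular, $p_R=n_+(\widetilde H_\theta|_R)$ does not depend on $\theta$.

\emph{Step 2. An upper bound for the second variation.}
Let $Z_1$ consist of those $z\in Z_0$ for which the numbers $e^{i\theta^0_{zv}}$, over the neighbors
$v\in S$, agree up to sign, and let $Z_2=Z_0\setminus Z_1$. By a gauge transformation on $Z_1$ we make
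these numbers real for $z\in Z_1$. After that we set $\theta^0=0$ on the edges not meeting $S$. Write
$\widetilde H=\widetilde H_{\theta^0}$.

Consider the real function $\Phi(\theta,f)=\widetilde H_\theta[f]$. As $n_+(\widetilde H_\theta)$ is
constant, the spectral subspace $\mathcal N_\theta$ of the non-positive eigenvalues depends smoothly on
$\theta$. So $\mathcal N=\{(\theta,f):f\in\mathcal N_\theta\}$ is a submanifold of real codimension $2p$.
On it $\Phi\le0$, with equality at $(\theta^0,u)$.

At this point the differential of $\Phi$ vanishes along $\mathcal N$. It also vanishes in all
$f$-directions, since $\widetilde Hu=0$. These directions together span the whole space, so the point is
critical. The quadratic part $\mathcal B(\alpha,f)$ of $\Phi(\theta^0+\alpha,u+f)$ is then non-positive
on the tangent space of $\mathcal N$. Hence, as a real form,
\begin{equation}\label{eq-2p}
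n_+(\mathcal B)\le2p .
\end{equation}
Criticality also gives $\sin\theta^0_{vw}=0$ on the edges inside $S$. On these edges put
$c_{vw}=m_{vw}u_vu_w\cos\theta^0_{vw}\ne0$, and let $F_0$ be the set of edges with $c_{vw}>0$.
The equation $\widetilde Hu=0$ implies, for real $y$,
\begin{equation}\label{eq-gs}
\widetilde H|_S[y]=\sum_{vw\subset S}c_{vw}\Big(\frac{y_w}{u_w}-\frac{y_v}{u_v}\Big)^2 .
\end{equation}

\emph{Step 3. A lower bound for the second variation.}
Write $f=x+iy$ with real $x$, $y$. Expanding~\eqref{eq-H} we get
\begin{gather*}
\mathcal B=\mathcal B_0+2\sum_{zv:\ z\in Z_0,\ v\in S}
m_{zv}u_v\,\alpha_{zv}\im\big(e^{i\theta^0_{zv}}\bar f_z\big),\\
\mathcal B_0=\widetilde H[f]+\sum_{vw\subset S}c_{vw}
\Big[\alpha_{vw}^2+2\alpha_{vw}\Big(\frac{y_w}{u_w}-\frac{y_v}{u_v}\Big)\Big].
\end{gather*}
The variables $\alpha_{zv}$ occur only as multipliers of linear forms in $f$. These forms span a space of
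dimension $\nu=|Z_1|+2|Z_2|$. Their common kernel $\mathcal K$ is given by $f=0$ on $Z_2$ and $y=0$ on
$Z_1$. All terms of $\mathcal B_0$ which contain one of these $\nu$ coordinates can be absorbed by a
linear shift of the multipliers. Hence $n_+(\mathcal B)=\nu+n_+(\mathcal B_0|_{\mathcal K})$.

The matrix $\widetilde H|_{V\setminus Z_2}$ is real. By~\eqref{eq-gs}, on $\mathcal K$ we have
\[
\mathcal B_0=\widetilde H|_{V\setminus Z_2}[x]+\widetilde H|_R[y]
+\sum_{vw\subset S}c_{vw}\Big(\alpha_{vw}+\frac{y_w}{u_w}-\frac{y_v}{u_v}\Big)^2 .
\]
After a shift of the $\alpha_{vw}$ the three terms depend on separate variables. The first has
$n_+\ge p-|Z_2|$ by interlacing, the second has $n_+=p_R$, and the third has $n_+=|F_0|$. Comparing
with~\eqref{eq-2p} we obtain
\begin{equation}\label{eq-count}
p\ge|Z_0|+p_R+|F_0| .
\end{equation}

\emph{Step 4. Conclusion.}
By interlacing, $p\le|Z_0|+p_R+n_+(\widetilde H|_S)$. By~\eqref{eq-gs}, $n_+(\widetilde H|_S)$ is at most
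the rank of the linear forms $y_w/u_w-y_v/u_v$ with $vw\in F_0$. This rank is at most $|F_0|$, with equality
only if $F_0$ contains no cycle. Hence \eqref{eq-count} is an equality, and $(S,F_0)$ is a forest.

By step~1, the induction hypothesis applies to the family $\widetilde H_\theta|_R$. It gives a function
$u^R$ on $R$ with zero set $Z_R$, and a forest with edge set $F_R$, such that $|Z_R|+|F_R|=p_R$. Redefine
$u$ on $R$ to be $u^R$, and put $Z=Z_0\cup Z_R$ and $F=F_0\cup F_R$. Then $|Z|+|F|=p$. The left-hand side
of~\eqref{eq-sub} equals $\mu u_v$ for $v\in S$, and it is less than $\mu u_v$ for $v\in R\setminus Z_R$.
As $\mu<0$, it is negative in both cases.
\end{proof}

\end{document}
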